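\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\bx}{\boldsymbol x}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Conjugate units of small height]{Independent conjugate units of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Galois extensions $K/\Q$ containing a unit of arbitrarily small Weil height that has more than
$(\log [K:\Q])^{1.23}$ multiplicatively independent conjugates. The height can be taken to decay like a power of the
number of independent conjugates, and every conjugate lies close to the unit circle. It follows that the
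higher dimensional Lehmer inequality conjectured by Amoroso and David has no dimension free form, even for conjugate units
in a nilpotent extension of $\Q$. The proof combines Minkowski's convex body argument with the method
introduced by Croot, Lev, and Pach to bound sets without three term progressions. We apply that method to the Galois
module of units in a multiquadratic extension of a cyclotomic field.
\end{abstract}

\maketitle

\section{Introduction}

Let $l/\Q$ be a finite Galois extension with positive unit rank, and let $h$ denote the absolute logarithmic Weil height.
A unit of $l$ is a {\it Minkowski unit} if its conjugates generate a subgroup of finite index in $O_l^{\times}$.
Akhtari and Vaaler \cite{AV} proved that $l$ has a Minkowski unit whose height is at most twice the sum of the heights of
a system of fundamental units. Here we are concerned with the opposite question: how small can the height
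of a unit be, if the unit has many independent conjugates?

The expected answer comes from the higher dimensional form of Lehmer's problem. Amoroso and David \cite{AD}
(see also \cite[Conjecture 4.3]{Wal}) conjectured that for each $n$ there is a constant $c(n) > 0$ such that
\begin{equation}\label{intro1}
h(\alpha_1) h(\alpha_2) \cdots h(\alpha_n) \ge c(n) D^{-1}
\end{equation}
whenever $\alpha_1, \alpha_2, \dots , \alpha_n$ are multiplicatively independent elements of a number field of degree $D$.
They proved this up to a power of $\log 3D$. Amoroso and Viada \cite{AVi} obtained the explicit inequality
\begin{equation}\label{intro2}
h(\alpha_1) h(\alpha_2) \cdots h(\alpha_n) \ge D^{-1} \bigl(1050 n^5 \log 3D\bigr)^{-n^2 (n+1)^2}.
\end{equation}
By applying bounds of this type to conjugates, Amoroso and Masser \cite{AM} showed that a nonzero generator of a Galois
extension of degree $D$ is either a root of unity or has height $\gg_{\varepsilon} D^{-\varepsilon}$. A relative version
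is given in \cite{A+}. Smyth has asked whether the height of such a generator is bounded below by an absolute constant.
For recent results under restrictions on ramification, see \cite{JT}.

In these applications the number of independent conjugates grows with $D$, and so the dependence of (\ref{intro1}) on $n$
is decisive. The familiar examples suggest that one could take $c(n) = c^n$. The $m$-th roots of $n$ fixed independent units have
heights of order $1/m$, and generate a field of degree about $m^n$. The polynomial $x^{n+1} - x - 1$ has $n$ independent roots with
heights of order $1/n$, and its splitting field has degree $(n+1)!$. If $c(n) = c^n$ were admissible, then a number $\alpha$
with $n$ independent conjugates in a Galois extension of degree $D$ would satisfy
\begin{equation}\label{intro3}
h(\alpha) \ge c D^{-1/n}.
\end{equation}
The height would then be bounded below by an absolute constant as soon as $n \ge \log D$. In particular, there would be such a
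bound for all Minkowski units.

We prove that (\ref{intro3}) is false for units, as is every inequality $h(\alpha) \ge \varphi\bigl(D^{1/n}\bigr)$ with
$\varphi$ positive and decreasing.

\begin{theorem}\label{main1}
For every sufficiently large integer $n$ there exist a finite Galois extension $K/\Q$ and a unit $\alpha$ in $K$,
such that $\alpha$ has $n$ multiplicatively independent conjugates over $\Q$, and
\begin{equation*}
h(\alpha) \le n^{-1/40}, \qquad \log [K : \Q] \le n^{5/6}.
\end{equation*}
\end{theorem}

The two exponents can be traded against each other, and the bound on the height comes from a bound at every archimedean
place. We write
\begin{equation*}
H(x) = - x \log_2 x - (1 - x) \log_2 (1 - x)
\end{equation*}
for the binary entropy function.

\begin{theorem}\label{main2}
Let $\gamma$ and $\theta$ be real numbers such that
\begin{equation}\label{intro4}
0 < \gamma < \tfrac12, \quad\text{and}\quad H\bigl(\tfrac14 + \tfrac{\gamma}{2}\bigr) < \theta < 1.
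\end{equation}
For every sufficiently large integer $n$ there exist a finite Galois extension $K/\Q$ and a unit $\alpha$ in $K$
with the following properties.
\begin{itemize}
\item[(i)] The unit $\alpha$ has $n$ multiplicatively independent conjugates over $\Q$.
\item[(ii)] Every complex conjugate $z$ of $\alpha$ over $\Q$ satisfies $\bigl|\log |z|\bigr| \le n^{-\gamma}$. In particular,
$h(\alpha) \le n^{-\gamma}$.
\item[(iii)] We have $\log [K : \Q] \le n^{\theta}$.
\item[(iv)] The group $\Aut(K/\Q)$ is a $2$-group, and no odd prime ramifies in $K$.
\end{itemize}
\end{theorem}

We note that $H(\tfrac14) = 0.8112\ldots$, and its reciprocal is $1.2326\ldots$. When $\gamma$ is small, we therefore obtain units
with more than $(\log [K : \Q])^{1.23}$ independent conjugates. Because of (ii), the analogue of (\ref{intro3}) for the
logarithm of the house also fails. Thus Dimitrov's theorem \cite{Dim}, which settled the conjecture of Schinzel and Zassenhaus,
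has no dimension free extension to independent conjugate units. Theorem \ref{main2} has the following consequences for
(\ref{intro1}).

\begin{corollary}\label{cor1}
Let $c > 0$ and $0 \le a < 1 - H(\tfrac14) = 0.1887\ldots$.
\begin{itemize}
\item[(i)] For every sufficiently large $n$ there are multiplicatively independent conjugate units
$\alpha_1, \alpha_2, \dots , \alpha_n$ in a Galois extension of $\Q$ of some degree $D$, such that
\begin{equation*}
h(\alpha_1) h(\alpha_2) \cdots h(\alpha_n) < c^n D^{-n^a}.
\end{equation*}
\item[(ii)] If {\rm (\ref{intro1})} holds for conjugate units in Galois extensions of $\Q$, then
$c(n) \le n^{-n/2 + o(n)}$ as $n \rightarrow \infty$.
\end{itemize}
\end{corollary}

Our results do not contradict (\ref{intro1}) for any fixed $n$. They also leave open Smyth's question, and the
existence of an absolute lower bound for the height of a Minkowski unit, because our unit $\alpha$ neither generates $K$
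nor is a Minkowski unit of $K$. They show that the hypothesis $n \ge (\log D)^{1.23}$ is too weak to give such a bound.
We do not know if the exponents in Theorem \ref{main2} are best possible.

Both theorems are deduced from Theorem \ref{thmrad}, which is proved along the following lines. We take
$\alpha = \beta^{1/m}$, where $m$ is a power of $2$ and $\beta$ is a unit in a Galois extension $l/\Q$. The degree of $K$ is
then governed by the order of the group that the conjugates of $\beta$ generate modulo $m$-th powers. We need this group to be
very small, although many of the conjugates are independent. In section \ref{fields} we construct $l$ as an extension of a
cyclotomic field with group $G \cong (\Z/2\Z)^t$. The field $l$ has a small regulator, and its $2$-units modulo $m$-th powers
need only $2t$ generators as a $G$-module. In section \ref{groups} we show that a module of this kind has a submodule of
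relatively small index, in which {\it every} element generates a small $G$-module. The index is too small to obstruct a
lattice point count. In section \ref{units} that count produces a unit $\beta$ in the submodule, with height at most $t^3$ and
with at least $2^t/(8t)$ independent conjugates.

The argument of section \ref{groups} adapts the lemma of Croot, Lev, and Pach \cite{CLP}, which was also the basis of the
cap set bound of Ellenberg and Gijswijt \cite{EG}. Its formulation in terms of ideals in a group ring goes back to Petrov
\cite{Pet} and to \cite{BCC}. The fields in section \ref{fields} are $2$-regular in the sense of Gras and Jaulent \cite{GJ}, and
Lemmas \ref{lemodd} and \ref{lemnorm} are standard facts about such fields. Counting arguments in number fields of large
degree and small discriminant were recently used to disprove the unit distance conjecture; see \cite{Alon} for an account and
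for earlier uses. The new ingredient here is the use of the Croot--Lev--Pach method to control the degree of a Kummer extension.

\section{Preliminary lemmas}

Let $N \ge 2$, and let $\hH \subseteq \R^N$ be the hyperplane on which the co-ordinates sum to zero. We write $\det \Lambda$ for
the Euclidean covolume of a lattice $\Lambda$ of rank $N - 1$ in $\hH$.

\begin{lemma}\label{lemlattice}
Let $\Lambda$ be a lattice of rank $N-1$ in $\hH$, let $Y > 0$, and set
\begin{equation*}
\Lambda(Y) = \{\bx \in \Lambda : \|\bx\|_{\infty} \le Y\}.
\end{equation*}
\begin{itemize}
\item[(i)] The set $\Lambda(Y)$ has at least $Y^{N-1}/\det \Lambda$ elements.
\item[(ii)] If $\|\bx\|_{\infty} \ge \delta > 0$ for each nonzero $\bx$ in $\Lambda$, then a linear subspace of $\R^N$ with
dimension $e$ contains at most $(1 + 2Y/\delta)^e$ elements of $\Lambda(Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B = \{\bx \in \hH : \|\bx\|_{\infty} \le Y/2\}$. Every central section of the cube $[-\frac12, \frac12]^N$ has volume at
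least $1$, by \cite{Vaa}. Hence $B$ has volume at least $Y^{N-1}$. Averaging over $\hH/\Lambda$, we find a translate of $B$
that contains at least $Y^{N-1}/\det \Lambda$ points of $\Lambda$. If we subtract one of these points from all of them, we obtain
distinct points of $\Lambda(Y)$. This proves (i).

For (ii) we work inside the subspace, with the norm $\|\ \|_{\infty}$. The open balls of radius $\delta/2$ about the points in
question are disjoint, and they lie in the ball of radius $Y + \delta/2$ about the origin. Now compare volumes.
\end{proof}

For a positive integer $t$ and a real number $s \ge 0$, we set
\begin{equation*}
V_t(s) = \sum_{0 \le i \le s} \binom{t}{i}.
\end{equation*}

\begin{lemma}\label{lembinom}
If $0 < s \le t/2$ and $0 \le x \le t/2$, then
\begin{equation*}
V_t(s) \le 2^{t H(s/t)}, \quad\text{and}\quad V_t(t/2 - x) \le 2^t \exp\bigl(-2x^2/t\bigr).
\end{equation*}
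\end{lemma}

\begin{proof}
For $0 < z \le 1$ and $s \ge 0$ we have $V_t(s) \le z^{-s} (1 + z)^t$. The choice $z = s/(t - s)$ gives the first inequality.
The choices $s = t/2 - x$ and $z = \exp(-4x/t)$ give the second, because $\cosh y \le \exp(y^2/2)$.
\end{proof}

\section{Modules over elementary abelian groups}\label{groups}

In this section $G$ is an elementary abelian group of order $2^t$, with generators $\sigma_1, \sigma_2, \dots , \sigma_t$.
We write $R = \Z[G]$, and we fix an integer $m = 2^j$ with $j \ge 1$. For each subset $A \subseteq \{1, 2, \dots , t\}$ we define
\begin{equation*}
y_A = \prod_{i \in A} (1 - \sigma_i).
\end{equation*}
These $2^t$ elements form a $\Z$-basis of $R$. From $(1 - \sigma_i)^2 = 2(1 - \sigma_i)$ we get
\begin{equation}\label{group1}
y_A y_B = 2^{|A \cap B|} y_{A \cup B}.
\end{equation}
For an integer $u$, let $J_u$ be the $\Z$-span of the elements $y_A$ with $|A| \ge u$. By (\ref{group1}), each $J_u$ is an
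ideal of $R$. The ideal $J_1$ is the augmentation ideal.

\begin{lemma}\label{lemnak}
Let $X$ be an $R$-module such that $mX = 0$. If the abelian group $X/J_1 X$ can be generated by $g$ elements, then the
$R$-module $X$ can be generated by $g$ elements.
\end{lemma}

\begin{proof}
Let $X'$ be the submodule generated by lifts of the $g$ generators. Then $X = X' + J_1 X$, and by iteration $X = X' + J_1^{t+j} X$.
A product of $t + j$ factors of the form $1 - \sigma_i$ is equal to $2^{t + j - |A|} y_A$ for some $A$, and so it belongs to $mR$.
Therefore $J_1^{t+j} X = 0$, and $X = X'$.
\end{proof}

The next result is our form of the Croot--Lev--Pach lemma. It will be applied with $u$ slightly less than $t/2$, so that
$s$ is close to $t/4 + j/2$.

\begin{lemma}\label{lemCLP}
Let $X$ be an $R$-module that is generated by $g$ elements and satisfies $mX = 0$. Let $u$ and $s$ be nonnegative integers such that
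\begin{equation}\label{group2}
2s \ge t - u + j.
\end{equation}
Then the following hold.
\begin{itemize}
\item[(i)] The submodule $J_u X$ has index at most $m^{g V_t(u)}$ in $X$.
\item[(ii)] For each $x$ in $J_u X$, the submodule $R x$ has order at most $m^{(g + 1) V_t(s)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_1, x_2, \dots , x_g$ generate $X$. The abelian group $X/J_u X$ is generated by the images of the elements $y_A x_i$ with
$|A| < u$. There are at most $g V_t(u)$ of these, and each has order dividing $m$. This proves (i).

Suppose that $|A| \ge s$ and $|B| \ge u$. If $|A \cap B| \ge j$, then $y_A y_B$ belongs to $mR$ by (\ref{group1}). Otherwise
(\ref{group2}) shows that
\begin{equation*}
|A \cup B| > s + u - j \ge t - s.
\end{equation*}
It follows that
\begin{equation}\label{group3}
J_s J_u \subseteq mR + J_{t-s}.
\end{equation}
Now let $x$ belong to $J_u X$. Using (\ref{group3}) we find that
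\begin{equation}\label{group4}
R x = \sum_{|A| < s} \Z y_A x + J_s x \subseteq \sum_{|A| < s} \Z y_A x + J_{t-s} X.
\end{equation}
As $J_{t-s}$ is an ideal, the abelian group $J_{t-s} X$ is generated by the elements $y_C x_i$ with $|C| \ge t - s$. Passing to
complements, we see that there are $V_t(s)$ such subsets $C$. Thus the group on the right of (\ref{group4}) is generated by at
most $(g + 1) V_t(s)$ elements, and (ii) follows.
\end{proof}

\section{The Galois action on $2$-units}\label{fields}

For a number field $k$ we write
\begin{equation*}
S_k = O_k[\tfrac12]^{\times}
\end{equation*}
for its group of $2$-units. We say that $k$ is {\it admissible} if it can be reached from $\Q(\sqrt{-1})$ by a finite chain of
quadratic extensions, each of which is unramified at all primes that do not divide $2$. An admissible field is totally complex.

\begin{lemma}\label{lemodd}
An admissible field has odd class number, and has exactly one prime ideal above $2$.
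\end{lemma}

\begin{proof}
Both assertions hold for $\Q(\sqrt{-1})$. Assume that they hold for $k$, and that $k'/k$ is the next extension in the chain.
Since the class number of $k$ is odd, $k'/k$ is ramified at some place. The only candidate is the prime above $2$, which is
therefore totally ramified. Iwasawa's theorem \cite[Theorem 10.4]{Was} states that in a Galois $p$-extension with at most one
ramified place, $p$ divides the class number of the top field only if it divides that of the base field. Hence the class number of $k'$
is odd.
\end{proof}

\begin{lemma}\label{lemnorm}
Let $k$ be admissible, let $k'/k$ be a quadratic extension unramified outside $2$, and let $\sigma$ generate $\Aut(k'/k)$. Then
\begin{equation*}
\Norm_{k'/k} : S_{k'} \rightarrow S_k
\end{equation*}
is surjective, and its kernel is $\{\eta/\sigma(\eta) : \eta \in S_{k'}\}$.
\end{lemma}

\begin{proof}
Let $\xi$ in $S_{k'}$ have norm $1$. By Hilbert's Theorem 90 we have $\xi = z/\sigma(z)$ for some nonzero $z$ in $k'$. The fractional
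ideal $z O_{k'}[\frac12]$ is fixed by $\sigma$. As no prime of $O_k[\frac12]$ ramifies, this ideal is extended from a
fractional ideal $\mathfrak a$ of $O_k[\frac12]$. Taking norms shows that $\mathfrak a^2$ is principal. By Lemma \ref{lemodd}, the
ideal $\mathfrak a$ has a generator $b$ in $k$. Then $\eta = z/b$ belongs to $S_{k'}$, and $\xi = \eta/\sigma(\eta)$. This determines
the kernel, and shows that $H^1\bigl(\langle \sigma \rangle, S_{k'}\bigr)$ is trivial.

In a cyclic extension, the Herbrand quotient of the group of $S$-units is the product of the local degrees at the places of $S$,
divided by the global degree (see \cite[Chapter IX, section 4]{Lang}). Here the local degree is $2$ at the unique prime above $2$,
and is $1$ at each archimedean place. Thus the Herbrand quotient of $S_{k'}$ is $1$. It follows that
$S_k/\Norm_{k'/k}(S_{k'})$ is trivial.
\end{proof}

We can now construct the fields that will be used in the rest of the paper.

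\begin{lemma}\label{lemfield}
Let $t \ge 4$, let $f$ be the power of $2$ such that $2t \le f < 4t$, and let $k = \Q(\zeta_{2f})$, so that $[k : \Q] = f$.
There exists an extension $l/k$, with absolute degree $d = 2^t f$, that has the following properties.
\begin{itemize}
\item[(i)] The extension $l/\Q$ is Galois, no odd prime ramifies in $l$, and $G = \Aut(l/k)$ is elementary abelian of order $2^t$.
\item[(ii)] For each power $m \ge 2$ of $2$, the $\Z[G]$-module $S_l/S_l^m$ can be generated by $2t$ elements.
\item[(iii)] The regulator satisfies $\Reg(l) \le 2d (32 t)^d$.
\end{itemize}
\end{lemma}

\begin{proof}
The field $k$ is admissible and has $f/2$ archimedean places. Hence $S_k$ is the product of a cyclic group of even order and a free
abelian group of rank $f/2$. It can be generated by $f/2 + 1 \le 2t$ elements. The space $S_k/S_k^2$ has dimension $f/2 + 1 > t$ over
$\mathbb F_2$, and it embeds in $k^{\times}/(k^{\times})^2$. The $2$-group $\Aut(k/\Q)$ preserves a complete flag in this space.
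We select an invariant subspace of dimension $t$, and we let $l$ be the field obtained from $k$ by adjoining the square roots of its
elements. Then (i) follows from Kummer theory.

To prove (ii), choose a chain $k = l_0 \subset l_1 \subset \cdots \subset l_t = l$ of quadratic extensions. Each $l_i$ is
admissible, and $G$ acts on $S_{l_i}$. We use additive notation for this action. By Lemma \ref{lemnorm}, the norm is a surjective
$G$-homomorphism $S_{l_i} \rightarrow S_{l_{i-1}}$ with kernel contained in $J_1 S_{l_i}$. It therefore induces an isomorphism
\begin{equation*}
S_{l_i}/J_1 S_{l_i} \cong S_{l_{i-1}}/J_1 S_{l_{i-1}}.
\end{equation*}
We conclude that $S_l/J_1 S_l \cong S_k$. Now (ii) follows from Lemma \ref{lemnak}.

For (iii) we first estimate the discriminant $\Delta_l$. We have $|\Delta_k| = f^f$, and the prime of $k$ above $2$ is generated
by $1 - \zeta_{2f}$. Each quadratic subextension of $l/k$ can be written as $k(\sqrt{\eta})$, where $\eta$ is either a unit or a
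generator of this prime. Its relative discriminant divides $4 \eta$, and so it divides $8$. By the conductor-discriminant formula,
the relative discriminant of $l/k$ is the product of these $2^t - 1$ ideals. Therefore
\begin{equation}\label{field1}
|\Delta_l| \le (8 f)^d \le (32 t)^d.
\end{equation}
Let $\kappa$ be the residue at $1$ of the Dedekind zeta function of $l$. Louboutin \cite{Lou} proved the first of the inequalities
\begin{equation*}
\kappa \le \biggl(\frac{e \log |\Delta_l|}{2(d - 1)}\biggr)^{d-1} \le |\Delta_l|^{1/2},
\end{equation*}
and the second follows from $e x \le e^x$. The number of roots of unity in $l$ is a power of $2$, and so it is at most $2d$.
The class number formula now gives
\begin{equation*}
\Reg(l) \le 2d\, \kappa\, |\Delta_l|^{1/2} \le 2d\, |\Delta_l|.
\end{equation*}
Together with (\ref{field1}), this proves (iii).
\end{proof}

\section{Conjugate units modulo powers}\label{units}

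In this section and the next, $t$ is a large integer, and $f$, $k$, $l$, $d$, and $G$ are as in Lemma \ref{lemfield}.
We set $N = d/2$, which is the number of archimedean places of $l$. At each such place $w$, let $\|\ \|_w$ be the absolute
value that extends the usual one on $\Q$. We use the logarithmic map
\begin{equation*}
L : O_l^{\times} \rightarrow \hH \subseteq \R^N, \qquad L(\eta) = \bigl(\log \|\eta\|_w\bigr)_w.
\end{equation*}
Because $l$ is totally complex, its image is a lattice with
\begin{equation}\label{unit1}
\det L\bigl(O_l^{\times}\bigr) = 2^{1-N} \sqrt{N} \Reg(l).
\end{equation}
Dimitrov's theorem \cite{Dim} asserts that a nonzero algebraic integer of degree at most $d$ is either a root of unity, or has a
conjugate with modulus at least $2^{1/(4d)}$. Hence
\begin{equation}\label{unit2}
\|\bx\|_{\infty} \ge \frac{1}{6d} \quad\text{for each nonzero $\bx$ in $L\bigl(O_l^{\times}\bigr)$}.
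\end{equation}

The group $G$ acts on $\R^N$ by permuting the places, and $L$ commutes with this action. The $f/2$ archimedean places of $k$ are
complex, so each of them splits completely in $l$. Thus $\R^N$ is a sum of $f/2$ copies of the regular representation of $G$, and
\begin{equation}\label{unit3}
\R^N = \bigoplus_{\chi} W_{\chi}, \qquad \dim W_{\chi} = f/2.
\end{equation}
Here $\chi$ runs over the $2^t$ characters $G \rightarrow \{\pm 1\}$, and $G$ acts on $W_{\chi}$ through $\chi$. We write
$\rho(\bx)$ for the number of nonzero components of $\bx$ in the decomposition (\ref{unit3}). The projections onto the summands are
given by elements of $\R[G]$. Therefore $\rho(\bx)$ is the dimension of the space spanned by the $G$-orbit of $\bx$.

\begin{theorem}\label{thmunit}
There is an absolute constant $t_0$ with the following property. Let $t \ge t_0$, let $1 \le j \le t$, and set
\begin{equation}\label{unit4}
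m = 2^j, \quad\text{and}\quad V = V_t\bigl(t/4 + j/2 + t^{2/3}\bigr).
\end{equation}
Then there exists a unit $\beta$ in $O_l^{\times}$ such that the following hold.
\begin{itemize}
\item[(i)] We have $\|L(\beta)\|_{\infty} \le t^3$.
\item[(ii)] At least $2^t/(8t)$ of the units $\sigma(\beta)$, with $\sigma$ in $G$, are multiplicatively independent.
\item[(iii)] The conjugates of $\beta$ over $\Q$ generate a subgroup of $S_l/S_l^m$ with order at most $m^{12 t^2 V}$.
\end{itemize}
\end{theorem}

\begin{proof}
Each estimate below holds once $t$ exceeds an absolute constant. We apply Lemma \ref{lemCLP} with $X = S_l/S_l^m$, with $g = 2t$, and with
\begin{equation*}
u = \bigl\lfloor t/2 - t^{2/3} \bigr\rfloor, \qquad s = \bigl\lceil (t - u + j)/2 \bigr\rceil \le t/4 + j/2 + t^{2/3}.
\end{equation*}
Let $E \subseteq O_l^{\times}$ be the subgroup of units whose image in $X$ belongs to $J_u X$. Then $O_l^{\times}/E$ embeds in $X/J_u X$.
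From Lemma \ref{lemCLP} (i) and Lemma \ref{lembinom} we get
\begin{equation}\label{unit5}
\log_2 \bigl[O_l^{\times} : E\bigr] \le 2 t j V_t(u) \le 2 t^2 \exp\bigl(-2 t^{1/3}\bigr) 2^t \le N.
\end{equation}

We claim that every $\beta$ in $E$ satisfies (iii). By Lemma \ref{lemCLP} (ii), the $G$-orbit of $\beta$ generates a subgroup
$X_{\beta} \subseteq X$ with order at most $m^{(2t + 1) V}$. Let $\tau_1, \tau_2, \dots , \tau_f$ represent the left cosets of $G$ in
$\Aut(l/\Q)$. Each $\tau_i$ induces an automorphism of the group $X$, and the subgroup in (iii) is the product of the $f$ subgroups
$\tau_i(X_{\beta})$. Since $f (2t + 1) \le 12 t^2$, the claim follows.

It remains to find an element of $E$ that satisfies (i) and (ii). Let $\Lambda = L(E)$. Combining (\ref{unit1}), (\ref{unit5}), and
Lemma \ref{lemfield} (iii), we obtain
\begin{equation*}
\det \Lambda \le 2 \sqrt{N} \Reg(l) \le 8 N^{3/2} (32 t)^{2N} \le \bigl(t^3/2\bigr)^{N-1}.
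\end{equation*}
Hence Lemma \ref{lemlattice} (i) gives
\begin{equation}\label{unit6}
\bigl|\Lambda\bigl(t^3\bigr)\bigr| \ge 2^{N-1}.
\end{equation}

Next we count the points $\bx$ in $\Lambda\bigl(t^3\bigr)$ with $\rho(\bx) < 2^t/(8t)$. Such a point lies in a sum of fewer than
$2^t/(8t)$ of the spaces $W_{\chi}$, and this sum has dimension at most $N/(8t)$. As $f \ge 8$, the number of possible sums is at most
$2^{2^t} \le 2^{N/4}$. We also have
\begin{equation*}
1 + 12 d t^3 \le 1 + 48 t^4 2^t \le 2^{2t}.
\end{equation*}
By (\ref{unit2}) and Lemma \ref{lemlattice} (ii), each of these sums contains at most
\begin{equation*}
\bigl(2^{2t}\bigr)^{N/(8t)} = 2^{N/4}
\end{equation*}
points of $\Lambda\bigl(t^3\bigr)$. So there are at most $2^{N/2}$ points $\bx$ in $\Lambda\bigl(t^3\bigr)$ with $\rho(\bx) < 2^t/(8t)$.

Comparing this with (\ref{unit6}), we find $\beta$ in $E$ such that $\|L(\beta)\|_{\infty} \le t^3$ and
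$\rho\bigl(L(\beta)\bigr) \ge 2^t/(8t)$. Then at least $2^t/(8t)$ of the vectors $L\bigl(\sigma(\beta)\bigr)$, with $\sigma$ in $G$,
are linearly independent. The corresponding units are multiplicatively independent, and the proof is complete.
\end{proof}

\section{Radicals: Existence of units of small height}

We now extract an $m$-th root of the unit constructed in the previous section.

\begin{theorem}\label{thmrad}
Let $t \ge t_0$ and $1 \le j \le t$, and let $m$ and $V$ be given by {\rm (\ref{unit4})}. Then there exist a finite Galois extension
$K/\Q$ and a unit $\alpha$ in $K$ such that the following hold.
\begin{itemize}
\item[(i)] The unit $\alpha$ has at least $2^t/(8t)$ multiplicatively independent conjugates over $\Q$.
\item[(ii)] Every complex conjugate $z$ of $\alpha$ over $\Q$ satisfies $\bigl|\log |z|\bigr| \le t^3/m$.
\item[(iii)] We have $\log_2 [K : \Q] \le 15 t^3 V$.
\item[(iv)] The group $\Aut(K/\Q)$ is a $2$-group, and no odd prime ramifies in $K$.
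\end{itemize}
\end{theorem}

\begin{proof}
Let $\beta$ be the unit given by Theorem \ref{thmunit}, and let $K$ be the splitting field over $l$ of the polynomial
\begin{equation*}
\prod_{\tau \in \Aut(l/\Q)} \bigl(x^m - \tau(\beta)\bigr).
\end{equation*}
This polynomial has rational coefficients and $l/\Q$ is Galois, so $K/\Q$ is Galois. Let $\alpha$ in $K$ satisfy $\alpha^m = \beta$.
Then $\alpha$ is a unit. The $m$-th power of a conjugate of $\alpha$ is a conjugate of $\beta$, and every conjugate of $\beta$ arises in
this way. Therefore (i) and (ii) follow from (ii) and (i), respectively, in Theorem \ref{thmunit}.

The field $K$ is a Kummer extension of $l' = l(\zeta_m)$. Its degree over $l'$ is the order of the subgroup generated by the conjugates
of $\beta$ in $(l')^{\times}$ modulo $m$-th powers. This subgroup is a quotient of the one in Theorem \ref{thmunit} (iii). Hence
$[K : \Q]$ is a power of $2$, and
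\begin{equation*}
[K : \Q] \le d \cdot m \cdot m^{12 t^2 V}.
\end{equation*}
Since $d \le 2^{2t}$ and $m \le 2^t$, we obtain (iii). Finally, the discriminant of $x^m - \tau(\beta)$ is the product of a unit and a
power of $2$. Thus $K/l$ is unramified outside $2$, and (iv) follows.
\end{proof}

We now prove Theorem \ref{main2}. Let $\gamma$ and $\theta$ satisfy (\ref{intro4}), and let $n$ be large. We take $t$ to be the least
positive integer such that $2^t/(8t) \ge n$, so that
\begin{equation*}
n \le 2^t = n^{1 + o(1)}.
\end{equation*}
We set
\begin{equation*}
j = \lceil \gamma t + 3 \log_2 t \rceil.
\end{equation*}
For large $n$ we have $t \ge t_0$ and $j \le t$, and Theorem \ref{thmrad} applies. Its conclusions (i) and (iv) give (i) and (iv) of
Theorem \ref{main2}. Conclusion (ii) follows from
\begin{equation*}
t^3/m \le 2^{-\gamma t} \le n^{-\gamma},
\end{equation*}
because the height of an algebraic integer is the mean of $\log^+ |z|$ over its conjugates. As $n \rightarrow \infty$ we have
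\begin{equation*}
\frac{t/4 + j/2 + t^{2/3}}{t} \rightarrow \frac14 + \frac{\gamma}{2} < \frac12.
\end{equation*}
Then Lemma \ref{lembinom} shows that
\begin{equation*}
\log [K : \Q] \le 15 t^3 V \le n^{H(1/4 + \gamma/2) + o(1)}.
\end{equation*}
The right hand side is at most $n^{\theta}$ for large $n$, and this proves (iii).

Theorem \ref{main1} is the case $\gamma = 1/40$ and $\theta = 5/6$. These values satisfy (\ref{intro4}), because
$H(21/80) = 0.830\ldots < 5/6$.

It remains to prove Corollary \ref{cor1}. Let $\alpha_1, \alpha_2, \dots , \alpha_n$ be the independent conjugates given by
Theorem \ref{main2}, and let $D = [K : \Q]$. Then
\begin{equation}\label{rad1}
h(\alpha_1) h(\alpha_2) \cdots h(\alpha_n) \le n^{-\gamma n}, \quad\text{and}\quad D \le \exp\bigl(n^{\theta}\bigr).
\end{equation}
For (i), we select $\gamma$ and $\theta$ satisfying (\ref{intro4}) with $a + \theta \le 1$. This is possible because
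$a + H(\frac14) < 1$. Then $c^n D^{-n^a} \ge (c/e)^n$, and this exceeds $n^{-\gamma n}$ for large $n$. For (ii), the inequalities
(\ref{intro1}) and (\ref{rad1}) give $c(n) \le e^n n^{-\gamma n}$ for large $n$. As $\gamma$ can be taken arbitrarily close to
$\frac12$, the corollary follows.

\end{document}
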